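\documentclass{amsart}
\usepackage{a4wide,amssymb}

\newcommand{\w}{\omega}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\uhr}{{\upharpoonright}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\otp}{\operatorname{otp}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{problem}{Problem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[On the Scarborough--Stone problem]{On the Scarborough--Stone problem and sequentially compact $\R$-rigid spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A topological space is called {\em Urysohn} if any two of its points have disjoint closed neighborhoods. We prove that every model in which the Singular Cardinal Hypothesis fails has a forcing extension in which all products of sequentially compact Urysohn spaces, and in particular of sequentially compact regular spaces, are countably compact. Hence the Scarborough--Stone problem is independent of ZFC, relative to large cardinals. We also construct in ZFC a separable and a first countable regular sequentially compact space on which all continuous real-valued functions are constant. These spaces answer questions of Bardyla and Zdomskyy and of Tzannes.
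\end{abstract}
\maketitle

\section{Introduction}

How far from being compact can a regular sequentially compact space be? The oldest form of this question concerns products and goes back to 1966.

\begin{problem}[Scarborough and Stone \cite{SS}]\label{pSS}
Is every product of regular sequentially compact spaces countably compact?
\end{problem}

Rajagopalan and Woods \cite{RW} found a counterexample with locally compact Hausdorff factors under CH, and van Douwen \cite{int} found one under $\mathfrak b=\mathfrak c$. The original question mentioned no separation axiom. Regularity became a part of it because of the following result.

\begin{theorem}[Nyikos and Vaughan \cite{NV92}]\label{NV}
There is in ZFC a family of sequentially compact Hausdorff spaces whose product is not countably compact.
\end{theorem}

In the positive direction, Nyikos, Soukup and Veli\v{c}kovi\'c \cite{NSV} proved under PFA that products of hereditarily normal sequentially compact spaces are countably compact. Whether a positive answer to Problem~\ref{pSS} is consistent has remained open, see the survey \cite{Va07} and the recent paper \cite{CDS}.

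Another form of the question concerns continuous functions. A space is {\em $\R$-rigid} if all continuous real-valued functions on it are constant. In their work around Nyikos' problem, Bardyla and Zdomskyy \cite{BZ} constructed in ZFC a regular separable sequentially compact space which is not Tychonoff, and asked for more.

\begin{problem}[{\cite[Problem 6]{BZ}}]\label{pBZ}
Can a regular separable sequentially compact $\R$-rigid space be constructed in ZFC?
\end{problem}

\begin{problem}[Tzannes, {\cite[Problem C65]{Prob}}]\label{pT}
Is there a regular first countable countably compact $\R$-rigid space?
\end{problem}

Consistent examples for both problems are given in \cite{BZ} and, under $\w_1<\mathfrak b=\mathfrak s=\mathfrak c$, in \cite{BNZ}.

The main result of this paper is Theorem~\ref{main}: if the Singular Cardinal Hypothesis (SCH) fails, then in some forcing extension every product of sequentially compact Urysohn spaces is countably compact. The failure of SCH is consistent relative to a measurable cardinal $\nu$ of Mitchell order $\nu^{++}$, see \cite{Gi}. So Problem~\ref{pSS} is independent of ZFC relative to this assumption. We do not know whether large cardinals are necessary. In Theorem~\ref{rigid} and Corollary~\ref{crigid} we answer Problems~\ref{pBZ} and~\ref{pT} affirmatively in ZFC.

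The proof of the main theorem uses three properties of the extension, where $\mu$ is a cardinal at which SCH fails. Families of at most $\mu$ sets with infinite finite intersections have pseudointersections (Section~\ref{sF}). The algebra $\mathcal P(\w)$ has the $\mu^+$-Freese--Nation property (Section~\ref{sI}). Finally, there is an ultrafilter which is well approximated by $\mu$ members of any dense subfamily of $[\w]^\w$ (Section~\ref{sU}). In Section~\ref{sM} these are combined with an almost disjoint family of $\mu^{++}$ countable subsets of $\mu$.

All regular spaces are assumed to be $T_1$. For undefined notions we refer to \cite{int,Eng,Jech}.

\section{An iteration with finite conditions}\label{sF}

Let $(\spadesuit)$ be the assertion ``there is a cardinal $\mu>\mathfrak c$ such that $\mu^\w=2^\mu=\mu^{++}$ and $\square_{\mu^+}$ holds''.

\begin{lemma}\label{prep}
If SCH fails, then $(\spadesuit)$ holds in some forcing extension.
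\end{lemma}

\begin{proof}
By Silver's theorem \cite[Chapter 8]{Jech}, SCH fails at a cardinal of countable cofinality. Thus $\mu^\w\geq\mu^{++}$ for some $\mu>\mathfrak c$. Collapse $2^\mu$ to $\mu^{++}$ with conditions of size $\leq\mu^+$, and then force with Jensen's poset for adding a $\square_{\mu^+}$-sequence (see \cite{CFM}). Neither step adds $\mu^+$-sequences of ordinals, so $(\spadesuit)$ holds afterwards.
\end{proof}

Until the end of Section~\ref{sM} the ground model $V$ satisfies $(\spadesuit)$, and we put
$$\theta=\mu^+,\qquad \lambda=\mu^{++},\qquad \kappa=(\mathfrak c^+)^V.$$
In $V$ we have $\lambda^\mu=\lambda$ and $\kappa^\w=\kappa<\mu$.

Our poset is the usual finite support iteration diagonalizing all filters with $\mu$ generators. We present it with finite conditions and restricted memory, an idea due to Shelah \cite{Sh}.

Let $\PP$ be the set of functions $q$ such that $\dom q\in[\lambda]^{<\w}$ and $q(\alpha)=(s^q_\alpha,F^q_\alpha)$, where $s^q_\alpha\in 2^{<\w}$ and $F^q_\alpha$ is a nonempty finite subset of $\mu$. We call $s^q_\alpha$ the {\em stem} of $q$ at $\alpha$, and put
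$$\supp q=\{(\alpha,j):\alpha\in\dom q,\ j\in F^q_\alpha\}.$$
A {\em real name} is a sequence $\tau=\langle\tau(k):k\in\w\rangle$ of countable subsets of $\PP$. Its support $\supp\tau$ is the union of the supports of all conditions occurring in it. Its value at a filter $G$ is $\tau^G=\{k:\tau(k)\cap G\neq\emptyset\}$.

Since $\lambda^\mu=\lambda$, we can fix real names $\tau_{\alpha,j}$, where $\alpha<\lambda$ and $j<\mu$, such that $\supp\tau_{\alpha,j}\subset\alpha\times\mu$ and every $\mu$-sequence of real names equals $\langle\tau_{\alpha,j}:j<\mu\rangle$ for some $\alpha$. By recursion on $\max\dom q$ we declare $r\leq q$ if for each $\alpha\in\dom q$:
\begin{itemize}
\item $\alpha\in\dom r$, $s^q_\alpha\subset s^r_\alpha$ and $F^q_\alpha\subset F^r_\alpha$;
\item if $j\in F^q_\alpha$, $k\in\dom s^r_\alpha\setminus\dom s^q_\alpha$ and $s^r_\alpha(k)=1$, then $r\leq e$ for some $e\in\tau_{\alpha,j}(k)$.
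\end{itemize}
The second requirement is void if $s^r_\alpha=s^q_\alpha$.

A set $S\subset\lambda\times\mu$ is {\em saturated} if $\supp\tau_{\alpha,j}\subset S$ for all $(\alpha,j)\in S$. By $\dom S$ we denote the projection of $S$ to $\lambda$. Put $\PP_S=\{q:\supp q\subset S\}$, and let $q\uhr S$ be the condition with support $S\cap\supp q$ whose stems are those of $q$. A set $a\subset\lambda$ is {\em hereditary} if $a\times\mu$ is saturated. In this case we write $\PP_a$ for $\PP_{a\times\mu}$. Every ordinal $\alpha\leq\lambda$ is hereditary, and both notions are preserved by unions and intersections.

\begin{lemma}\label{basic}
The relation $\leq$ is a partial order, and the following assertions hold.
\begin{itemize}
\item[$(i)$] If $S$ is saturated, then $r\leq r\uhr S$, and for $q\in\PP_S$ we have $r\leq q$ iff $r\uhr S\leq q$.
\item[$(ii)$] Finitely many conditions whose stems agree at common coordinates have a common extension. In particular, $\PP$ is ccc.
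\item[$(iii)$] If $a$ is hereditary, $r\in\PP_a$ and $r\leq q\uhr a$, then $r\cup q\uhr(\lambda\setminus a)$ extends both $r$ and $q$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $r'\leq r\leq q$. We show $r'\leq q$ by induction on $\max\dom q$. Let $j\in F^q_\alpha$, and let $k\notin\dom s^q_\alpha$ satisfy $s^{r'}_\alpha(k)=1$. If $k\in\dom s^r_\alpha$, then $r\leq e$ for some $e\in\tau_{\alpha,j}(k)$, and $r'\leq e$ by the inductive assumption. Otherwise the required $e$ is provided by $r'\leq r$.

Item $(i)$ follows by the same induction, since the conditions $e$ involved in the definition of $r\leq q$ belong to $\PP_S$. In $(ii)$ keep the stems and take the unions of the sets $F_\alpha$; the ccc then follows from the $\Delta$-system lemma. In $(iii)$ the requirements at coordinates in $a$ hold by $(i)$, and no stem outside $a$ is changed.
\end{proof}

Fix a $\PP$-generic filter $G$ over $V$. All cofinalities are preserved, and every subset of $\w$ in $V[G]$ is the value of a real name. By density, $y_\alpha=\bigcup_{q\in G}s^q_\alpha$ belongs to $2^\w$, and $\bigcup_{q\in G}\supp q=\lambda\times\mu$. Together with Lemma~\ref{basic}$(i)$ this shows that for saturated $S$ the set $G\cap\PP_S$ is a filter on $\PP_S$, whose stems at any $\alpha\in\dom S$ have union $y_\alpha$.

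If $a$ is hereditary, then $q\mapsto q\uhr a$ is a projection by Lemma~\ref{basic}. Hence $G_a=G\cap\PP_a$ is $\PP_a$-generic, and $G$ is generic over $V[G_a]$ for the poset $\PP/G_a=\{q:q\uhr a\in G_a\}$.

\begin{lemma}\label{precal}
Let $a$ be hereditary. In $V[G_a]$, for any conditions $q_i\in\PP/G_a$, $i<\kappa$, there is $I\in[\kappa]^\kappa$ such that $\{q_i:i\in I\}$ is centered in $\PP/G_a$.
\end{lemma}

\begin{proof}
Choose $I$ so that the sets $\dom q_i\setminus a$, $i\in I$, form a $\Delta$-system and the stems agree on its root. Given finitely many $i\in I$, take $r\in G_a$ below the corresponding $q_i\uhr a$. Join it with the parts of these $q_i$ outside $a$, as in Lemma~\ref{basic}$(ii)$ and $(iii)$.
\end{proof}

\begin{proposition}\label{pmu}
In $V[G]$, every family of at most $\mu$ subsets of $\w$ with infinite finite intersections has an infinite pseudointersection.
\end{proposition}

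\begin{proof}
The family has the form $\{\tau^G_{\alpha,j}:j<\mu\}$ for some $\alpha$. Put $Y=y_\alpha^{-1}(1)$. If $q\in G$ and $j\in F^q_\alpha$, then $Y\setminus\dom s^q_\alpha\subset\tau_{\alpha,j}^G$. It remains to see that $Y$ is infinite.

Let $m\in\w$, and let $q$ with $\alpha\in\dom q$ force that all finite intersections are infinite. There are $k\geq\max\{m,|s^q_\alpha|\}$ and $r\leq q$ such that $r$ extends an element of $\tau_{\alpha,j}(k)$ for each $j\in F^q_\alpha$. Let $t\in 2^{k+1}$ extend $s^q_\alpha$ by zeros followed by $t(k)=1$. Then $r\uhr\alpha\cup\{(\alpha,(t,F^q_\alpha))\}\cup q\uhr(\alpha,\lambda)$ extends $q$ and forces $k\in Y$.
\end{proof}

\section{Interpolation in the extension}\label{sI}

In this section we separate any two disjoint subsets of $\w$ by a set which depends only on countably many coordinates common to both of them.

\begin{lemma}\label{amal}
Let $S,T$ be saturated, and let $H\subset\PP_S$ and $K\subset\PP_T$ be filters on these posets, lying in $V[G]$. Assume that $\bigcup_{r\in H}s^r_\alpha=y_\alpha=\bigcup_{r\in K}s^r_\alpha$ for every $\alpha\in\dom S\cap\dom T$. Then any $r\in H$ and $r'\in K$ are compatible.
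\end{lemma}

\begin{proof}
If the stems of $r$ and $r'$ agree at all common coordinates, apply Lemma~\ref{basic}$(ii)$. Otherwise we use induction on the largest common coordinate $\alpha$ at which they differ. Both stems are initial segments of $y_\alpha$, so by symmetry we may assume that $s^r_\alpha\subsetneq t=s^{r'}_\alpha$. Find $u\in H$ such that $u\leq r$ and $t\subset s^u_\alpha$, and put
$$r_1=u\uhr\alpha\cup\{(\alpha,(t,F^r_\alpha))\}\cup r\uhr(\alpha,\lambda)\in\PP_S.$$
Each requirement in $u\leq r_1$ is either trivial or a part of $u\leq r$. The requirements in $r_1\leq r$ at coordinates $\leq\alpha$ follow from $u\leq r$ and $r_1\uhr\alpha=u\uhr\alpha$, and the other ones are trivial. Thus $r_1\in H$ and $r_1\leq r$. The stems of $r_1$ and $r'$ agree at all common coordinates $\geq\alpha$, so these two conditions are compatible by the inductive assumption.
\end{proof}

Let $C\in V$ be a countable subset of $\lambda$. A {\em code over $C$} is a tuple
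$$x=(\preceq,n_0,\langle N_k:k\in\w\rangle,\langle\pi_\alpha:\alpha\in C\rangle)\in V,$$
where $\preceq$ partially orders a set $N\subset\w$, $n_0\in N$, $N_k\subset N$ and $\pi_\alpha:N\to2^{<\w}$. There are at most $\mathfrak c^V$ codes over $C$. In $V[G]$, let $B(x)$ be the set of all $k\in\w$ for which there is a filter $H$ on $(N,\preceq)$ such that
$$n_0\in H,\qquad H\cap N_k\neq\emptyset,\qquad \bigcup_{n\in H}\pi_\alpha(n)=y_\alpha\ \hbox{ for all }\alpha\in C.$$

The following objects are defined in $V$. Let $S_{\alpha,j}$ be the least saturated set containing $(\alpha,j)$, and let $a_\alpha$ be the least hereditary set containing $\alpha$. For a real name $\tau$, let $S_\tau$ be the least saturated set including $\supp\tau$, and let $a_\tau=\bigcup_{\alpha\in\dom S_\tau}a_\alpha$. The sets $S_{\alpha,j}$ and $S_\tau$ are countable, and $|a_\alpha|\leq\mu$. Put
$$\mathcal S_\alpha=\bigcup\{\mathcal P(\dom S_{\beta,j}):\beta\in a_\alpha,\ j<\mu\},\qquad
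\mathcal S_\tau=\mathcal P(\dom S_\tau)\cup\bigcup_{\alpha\in\dom S_\tau}\mathcal S_\alpha.$$
These are families of at most $\mu$ countable subsets of $\lambda$.

\begin{lemma}\label{inter}
Let $\tau,\sigma$ be real names with $\tau^G\cap\sigma^G=\emptyset$. Then there are a set $C$ and a code $x$ over $C$ such that:
\begin{itemize}
\item[$(i)$] $C$ is a finite union of members of $\mathcal S_\tau$, and also a finite union of members of $\mathcal S_\sigma$;
\item[$(ii)$] $\tau^G\subset B(x)$ and $B(x)\cap\sigma^G=\emptyset$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $q\in G$ force that the two sets are disjoint. Consider the countable saturated sets
$$S=S_\tau\cup\bigcup\{S_{\beta,j}:(\beta,j)\in\supp(q\uhr a_\tau)\},\qquad
T=S_\sigma\cup\bigcup\{S_{\beta,j}:(\beta,j)\in\supp(q\uhr a_\sigma)\}.$$
The set $C=\dom S\cap\dom T$ satisfies $(i)$. Identify the countable poset $\PP_S$ with a poset on a subset of $\w$. Let $x$ be the code in which $n_0=q\uhr a_\tau$, $N_k=\tau(k)$ and $\pi_\alpha(r)=s^r_\alpha$, where $\pi_\alpha(r)=\emptyset$ if $\alpha\notin\dom r$. The filter $G\cap\PP_S$ witnesses that $\tau^G\subset B(x)$.

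Suppose that $k\in B(x)\cap\sigma^G$, and let $H\subset\PP_S$ witness that $k\in B(x)$. Take $r\in H$ below $q\uhr a_\tau$ and below some $e\in\tau(k)$. Take $r'\in G\cap\PP_T$ below $q\uhr a_\sigma$ and below some $e'\in\sigma(k)$. By Lemma~\ref{amal}, $r$ and $r'$ have a common extension $u$. Both lie in $\PP_a$ for the hereditary set $a=a_\tau\cup a_\sigma$, so we may assume that $u\in\PP_a$. Then $u\leq q\uhr a$. By Lemma~\ref{basic}$(iii)$, some condition extends $q$, $e$ and $e'$, contrary to the choice of $q$.
\end{proof}

The next statement is the $\mu^+$-Freese--Nation property of $\mathcal P(\w)$, a notion introduced by Fuchino, Koppelberg and Shelah \cite{FKS}.

\begin{proposition}\label{FN}
In $V[G]$ there is a map $f:\mathcal P(\w)\to[\mathcal P(\w)]^{\leq\mu}$ such that for any disjoint $A,A'\subset\w$ there is $B\in f(A)\cap f(A')$ with $A\subset B$ and $B\cap A'=\emptyset$.
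\end{proposition}

\begin{proof}
Choose a real name $\tau$ for $A$. Let $f(A)$ consist of all sets $B(x)$, where $x$ is a code over a finite union of members of $\mathcal S_\tau$, and apply Lemma~\ref{inter}.
\end{proof}

\section{Construction of the ultrafilter}\label{sU}

We first use the square principle to represent $V[G]$ as the top of a suitable increasing chain of models of length $\theta$. For a related use of squares together with the Freese--Nation property see \cite{FS}.

Work in $V$. Fix a $\square_\theta$-sequence $\langle E_\beta:\beta<\lambda\hbox{ is a limit ordinal}\rangle$. Thus $E_\beta$ is a club in $\beta$, $\otp E_\beta\leq\theta$, and $E_{\beta'}=E_\beta\cap\beta'$ for each limit point $\beta'<\beta$ of $E_\beta$. Fix also surjections $e_\beta:\theta\to\beta+1$ for $\beta<\lambda$.

For $a\in[\lambda]^{\leq\mu}$ let $\bar a$ be the closure of $a$ in the order topology. It has size $\leq\mu$, and the limit points of $a$ have cofinality $\leq\mu$. So there is an ordinal $\rk(a)<\theta$ such that
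\begin{itemize}
\item $a\cap(\beta+1)\subset e_\beta[\rk(a)]$ for every $\beta\in\bar a$;
\item $\otp E_\beta<\rk(a)$ for every limit point $\beta$ of $a$.
\end{itemize}

Let $\chi$ be a sufficiently large regular cardinal. A {\em chain} is a continuous increasing sequence $\langle M_\xi:\xi<\theta\rangle\in V$ of elementary submodels of $H(\chi)^V$ of size $\mu$ such that $M_\xi\in M_{\xi+1}$, $\mu+1\subset M_0$, and $M_0$ contains the two sequences fixed above. Note that $M_\xi\cap\theta\in\theta$, and that each element of $M_\xi$ of size $\leq\mu$ is a subset of $M_\xi$.

\begin{lemma}\label{rank}
For every chain there is a club $D\subset\theta$ of limit ordinals such that for each $\delta\in D$:
\begin{itemize}
\item[$(i)$] $M_\delta\cap\theta=\delta$;
\item[$(ii)$] if $a\in[\lambda]^{\leq\mu}$ and $\rk(a)<\delta$, then $a\cap M_\delta\subset M_\xi$ for some $\xi<\delta$.
\end{itemize}
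\end{lemma}

\begin{proof}
The ordinals $\gamma_\xi=\sup(M_\xi\cap\lambda)$ form a strictly increasing continuous sequence. Let $\gamma$ be its supremum. Take a club $D$ of limit ordinals $\delta$ such that $(i)$ holds and $\gamma_\delta$ is the $\delta$-th element of $E_\gamma$. Then $\otp E_{\gamma_\delta}=\delta$ for $\delta\in D$.

Let $\delta\in D$, $\eta=\rk(a)<\delta$ and $a\cap M_\delta\neq\emptyset$. Put $\beta=\sup(a\cap M_\delta)\in\bar a$. If $\beta\in M_\delta$, choose $\xi<\delta$ with $\beta,\eta\in M_\xi$. Then $a\cap M_\delta\subset e_\beta[\eta]\subset M_\xi$, as required.

Suppose that $\beta\notin M_\delta$. Then $\beta$ is a limit point of $a$, so $\otp E_\beta<\delta$ and hence $\beta<\gamma_\delta$. Let $\beta'$ be the least ordinal in $M_\delta$ above $\beta$. Since $\sup(M_\delta\cap\beta')=\beta<\beta'<\lambda$, we have $\cf\beta'=\theta$. The increasing enumeration of $E_{\beta'}$ belongs to $M_\delta$, so $\sup(M_\delta\cap\beta')$ is the $\delta$-th element of $E_{\beta'}$. Thus $\otp E_\beta=\delta$, a contradiction.
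\end{proof}

Fix in $V$ a bijection $\varphi:[\lambda]^{\leq\w}\to\lambda$, and put
$$\rho(\alpha)=\sup\{\rk(\varphi[\mathcal S_\beta]):\beta\in a_\alpha\}<\theta,\qquad L_\eta=\{\alpha<\lambda:\rho(\alpha)<\eta\}.$$
If $\beta\in a_\alpha$, then $\rho(\beta)\leq\rho(\alpha)$. So the sets $L_\eta$, $\eta\leq\theta$, are hereditary. They increase continuously and $L_\theta=\lambda$. Let $V_\eta=V[G_{L_\eta}]$. Real names have countable supports, so if $\cf\eta>\w$, then each subset of $\w$ in $V_\eta$ belongs to some $V_\zeta$ with $\zeta<\eta$.

Let $\vec c=\langle c_\xi:\xi<\delta\rangle$ be a sequence of subsets of $\w$, where $\delta<\theta$ and $\cf\delta=\kappa$. We say that $\vec c$ {\em approaches} a family $u\subset\mathcal P(\w)$ if for each $A\in u$ the set $A\cap c_\xi$ is infinite for all sufficiently large $\xi<\delta$. The next proof adapts the familiar argument that forcing with a precaliber preserves gaps.

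\begin{lemma}\label{ultra}
In $V[G]$ there is a free ultrafilter $p$ on $\w$ such that for every $\eta<\theta$, each sequence in $V_\eta$ which approaches $p\cap V_\eta$ also approaches $p$.
\end{lemma}

\begin{proof}
Working in $V[G]$, we construct an increasing sequence of free ultrafilters $u_\eta$ on the Boolean algebras $\mathcal P(\w)\cap V_\eta$, $\eta\leq\theta$, such that for $\zeta\leq\eta$ each sequence in $V_\zeta$ approaching $u_\zeta$ approaches $u_\eta$. Then $p=u_\theta$ is as required.

For $Z\subset\delta$ and $m\in\w$ put $A(\vec c,Z,m)=\bigcup_{\xi\in Z}c_\xi\setminus m$. We use two observations.
\begin{itemize}
\item[(a)] If $\vec c\in V_\eta$ approaches $u_\eta$ and $Z\in V_\eta$ is unbounded in $\delta$, then $A(\vec c,Z,m)\in u_\eta$. Indeed, the complement of this set is almost disjoint from $c_\xi$ for all $\xi\in Z$.
\item[(b)] If $A\cap c_\xi$ is finite for unboundedly many $\xi$, then for some $m$ the set $Z=\{\xi:A\cap c_\xi\subset m\}$ is unbounded. For this set we have $A\cap A(\vec c,Z,m)=\emptyset$.
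\end{itemize}
Let $u_0$ be arbitrary.

{\bf Successor step.} Let $\mathcal G$ consist of all sets $A(\vec c,Z,m)$ such that $\vec c\in V_\eta$ approaches $u_\eta$, $m\in\w$, and $Z\in V[G]$ is unbounded in the length of $\vec c$. We claim that $\mathcal G$ has the finite intersection property.

Otherwise there are sequences $\vec c_1,\dots,\vec c_n\in V_\eta$ approaching $u_\eta$, of lengths $\delta_1,\dots,\delta_n$, and a condition $q\in\PP/G_{L_\eta}$ which forces over $V_\eta$ that $\bigcap_{l\leq n}A(\vec c_l,\dot Z_l,m_l)=\emptyset$ and that each $\dot Z_l$ is unbounded in $\delta_l$. In $V_\eta$ choose conditions $q_i\leq q$ and ordinals $\xi_{l,i}$ for $i<\kappa$ such that $q_i$ forces $\xi_{l,i}\in\dot Z_l$ for all $l$, and $\langle\xi_{l,i}:i<\kappa\rangle$ is increasing and cofinal in $\delta_l$. Take $I$ as in Lemma~\ref{precal} and put $Z'_l=\{\xi_{l,i}:i\in I\}\in V_\eta$. By (a), some $k$ belongs to all of the sets $A(\vec c_l,Z'_l,m_l)$. For each $l$ this is witnessed by an ordinal $\xi_{l,i_l}$ with $i_l\in I$. A common extension of $q_{i_1},\dots,q_{i_n}$ forces that $k\in\bigcap_{l\leq n}A(\vec c_l,\dot Z_l,m_l)$, a contradiction.

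Let $u_{\eta+1}$ be the trace on $V_{\eta+1}$ of an ultrafilter including $\mathcal G$. Constant sequences show that $A\setminus m\in\mathcal G$ for all $A\in u_\eta$ and $m\in\w$. So $u_{\eta+1}$ is free and extends $u_\eta$. By (b), every sequence in $V_\eta$ approaching $u_\eta$ approaches $u_{\eta+1}$.

{\bf Limit step.} Let $u_\eta$ be any ultrafilter on $\mathcal P(\w)\cap V_\eta$ extending $\bigcup_{\zeta<\eta}u_\zeta$. If $\cf\eta>\w$, then it equals this union and there is nothing to check.

Let $\cf\eta=\w$. Suppose that $\vec c\in V_\zeta$ approaches $u_\zeta$ for some $\zeta<\eta$, but that $A\in u_\eta$ witnesses that $\vec c$ does not approach $u_\eta$. Take $m$ and $Z\in V_\eta$ as in (b), and a $\PP_{L_\eta}$-name $\dot Z$ for $Z$. Let $\zeta\leq\eta_0<\eta_1<\dots$ be cofinal in $\eta$. Since conditions are finite, $Z$ is the union of the sets
$$Z_n=\{\xi:\hbox{some }q\in G_{L_{\eta_n}}\hbox{ forces }\xi\in\dot Z\}\in V_{\eta_n}.$$
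One of them is unbounded. By the inductive assumption and (a), the corresponding set $A(\vec c,Z_n,m)$ belongs to $u_{\eta_n}\subset u_\eta$. But it is disjoint from $A$, a contradiction.
\end{proof}

From now on $p$ is such an ultrafilter. A family $\mathcal D\subset[\w]^\w$ is {\em dense} if every infinite subset of $\w$ includes a member of $\mathcal D$. The following is the main result of this section.

\begin{proposition}\label{approx}
In $V[G]$, for every dense family $\mathcal D$ there are sets $c_\xi\in\mathcal D$, $\xi<\mu$, such that $|\{\xi<\mu: A\cap c_\xi\hbox{ is finite}\}|<\kappa$ for each $A\in p$.
\end{proposition}

\begin{proof}
Fix names $\dot p$ and $\dot{\mathcal D}$, and a condition $q_0\in G$ forcing that $\dot p$ is a free ultrafilter and $\dot{\mathcal D}$ is dense. Take a chain $\langle M_\xi:\xi<\theta\rangle$ such that $M_0$ contains these three objects, $\PP$, $\langle\tau_{\alpha,j}\rangle$, $\varphi$ and $\rho$. Let $D$ be the club given by Lemma~\ref{rank}. Recall that $M_\xi[G]$ is an elementary submodel of $H(\chi)^{V[G]}$ of size $\mu$.

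By Proposition~\ref{pmu} and elementarity, we can choose in $V$ real names $\sigma_\xi\in M_{\xi+1}$ such that $q_0$ forces $\sigma_\xi$ to be a member of $\dot{\mathcal D}$ which is almost contained in every element of $\dot p\cap M_\xi[\dot G]$. Put $c_\xi=\sigma_\xi^G$.

Let $\delta\in D$ have cofinality $\kappa$. We shall show that $\vec c=\langle c_\xi:\xi<\delta\rangle$ approaches $p$. If $\xi<\delta$ and $\alpha\in\dom\supp\sigma_\xi$, then $\alpha\in M_\delta$, and so $\rho(\alpha)\in M_\delta\cap\theta=\delta$. Hence $\vec c\in V_\delta$. By Lemma~\ref{ultra}, it suffices to show that $\vec c$ approaches $p\cap V_\delta$.

Let $A\in p\cap V_\delta$. Then $A=\tau^G$ for a real name $\tau$ with $\dom S_\tau\subset L_\delta$. For each of the countably many $\alpha\in\dom S_\tau$ we have $\rk(\varphi[\mathcal S_\alpha])<\delta$. So by Lemma~\ref{rank}, $\mathcal S_\alpha\cap M_\delta\subset M_\xi$ for some $\xi<\delta$. The remaining part $\mathcal P(\dom S_\tau)$ of $\mathcal S_\tau$ has size $\leq\mathfrak c^V<\cf\delta$. Therefore there is $\xi^*<\delta$ such that
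$$\mathcal S_\tau\cap M_\delta\subset M_{\xi^*}.$$

Suppose that $\xi^*\leq\xi<\delta$ and $A\cap c_\xi\subset m$. The set $c_\xi\setminus m$ has a real name $\sigma\in M_\delta$. Let $C$ and $x$ be given by Lemma~\ref{inter} for $\tau$ and $\sigma$. Since $\mathcal S_\sigma$ is an element of $M_\delta$ of size $\leq\mu$, we get $C\in M_\delta$. As $\mathfrak c^V<\mu$, all ground model subsets of $C$ belong to $M_\delta$ as well. But $C$ is a finite union of members of $\mathcal S_\tau$, so these members lie in $\mathcal S_\tau\cap M_\delta$, and hence $C\in M_{\xi^*}$.

There are fewer than $\mu$ codes over $C$, so $x\in M_{\xi^*}$ and $B(x)\in M_{\xi^*}[G]$. Since $A\subset B(x)$, we have $B(x)\in p\cap M_\xi[G]$, and thus $c_\xi\subset^*B(x)$. This contradicts $B(x)\cap c_\xi\subset m$. Hence $\vec c$ approaches $p$.

It follows that for any $A\in p$ the set $\{\xi\in D:A\cap c_\xi\hbox{ is finite}\}$ has size $<\kappa$. Otherwise the supremum of its first $\kappa$ elements would be an ordinal $\delta\in D$ of cofinality $\kappa$ at which the above conclusion fails. It remains to select $\mu$ elements of $D$ and to reindex.
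\end{proof}

\section{The problem of Scarborough and Stone}\label{sM}

A point $z$ of a space $X$ is a {\em $p$-limit} of a sequence $\langle w_k:k\in\w\rangle$ if $\{k:w_k\in O\}\in p$ for every neighborhood $O$ of $z$. The space $X$ is {\em $p$-compact} if every sequence in it has a $p$-limit \cite{Be}. Such spaces are countably compact. Since $p$-limits can be taken coordinatewise, any product of $p$-compact spaces is $p$-compact.

We need a standard weak form of the $\Delta$-system lemma.

\begin{lemma}\label{delta}
For any sets $f_\gamma$, $\gamma<\lambda$, of size $\leq\mu$ there are $\Gamma\in[\lambda]^\lambda$ and a set $R$ of size $\leq\mu$ such that the sets $f_\gamma\setminus R$, $\gamma\in\Gamma$, are pairwise disjoint.
\end{lemma}

\begin{proof}
We may assume that $f_\gamma\subset\lambda$. By Fodor's lemma, applied to the ordinals of cofinality $\theta$, there is $\beta<\lambda$ such that $f_\gamma\cap\gamma\subset\beta$ for $\lambda$ many $\gamma$. Write $\beta$ as an increasing union of $\theta$ sets of size $\leq\mu$. One of them, say $R$, includes $f_\gamma\cap\gamma$ for $\lambda$ many $\gamma$. Among these choose $\Gamma$ of size $\lambda$ so that $f_\gamma\subset\gamma'$ whenever $\gamma<\gamma'$ are in $\Gamma$.
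\end{proof}

We can now prove the main result of the paper.

\begin{theorem}\label{main}
If SCH fails, then in some forcing extension there is a free ultrafilter $p$ on $\w$ such that every sequentially compact Urysohn space is $p$-compact. In this extension every product of sequentially compact Urysohn spaces is countably compact.
\end{theorem}

\begin{proof}
By Lemma~\ref{prep} we may assume that $V$ satisfies $(\spadesuit)$. We work in $V[G]$ with the ultrafilter $p$ of Section~\ref{sU}. Suppose that a sequence $\langle w_k:k\in\w\rangle$ in a sequentially compact Urysohn space $X$ has no $p$-limit. For $O\subset X$ put $\tr(O)=\{k:w_k\in O\}$.

{\bf Step 1.} The family $\mathcal D$ of all $c\in[\w]^\w$ such that $\langle w_k:k\in c\rangle$ converges is dense. Take $c_\xi\in\mathcal D$, $\xi<\mu$, as in Proposition~\ref{approx}, and let $v_\xi$ be the limit of $\langle w_k:k\in c_\xi\rangle$.

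In $V$ the tree $\mu^{<\w}$ has $\mu$ nodes and $\lambda$ branches. So there is an almost disjoint family $\{x_i:i<\lambda\}\in V$ of countably infinite subsets of $\mu$. We say that $B\subset\w$ {\em captures} $i<\lambda$ if $c_\xi\subset^*B$ for infinitely many $\xi\in x_i$. We claim that
\begin{equation}\label{cap}
\hbox{every set }B\subset\w\hbox{ which captures }\lambda\hbox{ many ordinals belongs to }p.
\end{equation}
Indeed, if $B\notin p$, then $Z=\{\xi:c_\xi\subset^*B\}$ has size $<\kappa$. By the ccc, $Z$ is included in a set $Z'\in V$ of size $\kappa$. The infinite sets among $x_i\cap Z'$ are pairwise distinct countable subsets of $Z'$ lying in $V$. So $B$ captures at most $(\kappa^\w)^V=\kappa$ ordinals.

{\bf Step 2.} For each $i<\lambda$ let $z_i$ be the limit of a convergent subsequence of $\langle v_\xi:\xi\in x_i\rangle$. If $O$ is an open neighborhood of $z_i$, then $\tr(O)$ captures $i$. By \eqref{cap}, a point which equals $z_i$ for $\lambda$ many $i$ would be a $p$-limit of our sequence. Hence there are $\lambda$ distinct points among the $z_i$.

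Choose pairwise distinct ordinals $i(\gamma,\varepsilon)$, where $\gamma<\lambda$ and $\varepsilon\in\{0,1\}$, such that $z_{i(\gamma,0)}\neq z_{i(\gamma,1)}$. Choose open sets $O^\varepsilon_\gamma\ni z_{i(\gamma,\varepsilon)}$ with $\overline{O^0_\gamma}\cap\overline{O^1_\gamma}=\emptyset$. The set $U^\varepsilon_\gamma=\tr(O^\varepsilon_\gamma)$ captures $i(\gamma,\varepsilon)$.

{\bf Step 3.} Let $f$ be as in Proposition~\ref{FN}. Apply Lemma~\ref{delta} to the sets $f_\gamma=f(U^0_\gamma)\cup f(U^1_\gamma)$ to obtain $\Gamma$ and $R$. By Proposition~\ref{pmu} and the density of $\mathcal D$, there is $Y\in\mathcal D$ which is almost contained in every element of $R\cap p$. Let $z$ be the limit of $\langle w_k:k\in Y\rangle$.

For each $\gamma$ the point $z$ lies outside one of the two closures $\overline{O^\varepsilon_\gamma}$, so $Y\cap U_\gamma^\varepsilon$ is finite for some $\varepsilon$. Hence there are $\varepsilon\in\{0,1\}$ and $m\in\w$ such that $Y'=Y\setminus m$ is disjoint from $U^\varepsilon_\gamma$ for $\lambda$ many $\gamma\in\Gamma$. The set $f(Y')$ meets $f_\gamma\setminus R$ for at most $\mu$ many $\gamma\in\Gamma$. So by Proposition~\ref{FN}, for $\lambda$ many $\gamma$ there is $B_\gamma\in R$ with $U^\varepsilon_\gamma\subset B_\gamma$ and $B_\gamma\cap Y'=\emptyset$.

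Since $|R|\leq\mu$, a single set $B\in R$ equals $B_\gamma$ for $\lambda$ many $\gamma$. It captures $\lambda$ many ordinals, so $B\in p$ by \eqref{cap}. Then $Y\subset^*B$, which contradicts $B\cap Y'=\emptyset$.
\end{proof}

Together with the CH example of \cite{RW}, this gives the following.

\begin{corollary}
Assume that ZFC is consistent with the failure of SCH. Then the statement ``every product of sequentially compact regular spaces is countably compact'' is independent of ZFC. The same is true with ``regular'' replaced by ``Urysohn'', ``Tychonoff'' or ``locally compact Hausdorff''.
\end{corollary}

\begin{remark}
By Theorem~\ref{NV}, the word ``Urysohn'' in Theorem~\ref{main} cannot be replaced by ``Hausdorff''.
\end{remark}

The inequality $\mu^\w>\mu^+$ is essential for Step 1 of the proof. This leaves the following question.

\begin{problem}
Does a positive answer to Problem~\ref{pSS} imply the existence of an inner model with a measurable cardinal? Does it imply $\mathfrak c>\aleph_\w$?
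\end{problem}

\section{Sequentially compact $\R$-rigid spaces in ZFC}

Let $X$ be a regular non-normal space. The Jones machine (see \cite{J} or \cite[Section 2]{BZ}) produces a regular space $J=J^\circ\cup\{a,b\}$ with the following properties:
\begin{itemize}
\item $J^\circ$ is the union of a locally finite (in $J^\circ$) family $\{J_k:k\in\mathbb Z\}$ of closed copies of $X$, and $J_k\cap J_l\neq\emptyset$ iff $|k-l|\leq1$;
\item the sets $\{a\}\cup\bigcup_{k<-m}J_k$ and $\{b\}\cup\bigcup_{k>m}J_k$, $m\in\w$, form neighborhood bases at $a$ and at $b$;
\item $h(a)=h(b)$ for every continuous function $h:J\to\R$.
\end{itemize}
As in van Douwen's construction \cite{vD} and its modification in \cite{BZ}, we shall join pairs of points by copies of a space with the last property. Here the attached space is the resulting space itself, and its copies are attached in continuous families. For this reason no compactification is needed afterwards.

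Fix points $v_k\in J_k\cap J_{k+1}$. Let $\Gamma$ be the topological sum of the spaces $\Gamma_k=J_k\times\{k\}$, and define continuous maps $s,t:\Gamma\to J^\circ$ by $s(x,k)=x$ and $t(x,k)=v_k$. Let $I^\circ$ consist of all finite strings $g_1\dots g_nx$, where $n\geq0$, $g_i\in\Gamma$ and $x\in J^\circ$, and of all infinite strings $g_1g_2\dots$ of elements of $\Gamma$. Put $I=I^\circ\cup\{a,b\}$, so that $J\subset I$.

For $g\in\Gamma$ and $u\in I^\circ$ let $g\cdot u$ be the concatenation, and put $g\cdot a=s(g)$ and $g\cdot b=t(g)$. Longer products are evaluated from the right. Let
$$I_k=\Gamma_k\cdot I,\qquad L_m=\{a\}\cup\bigcup_{k<-m}I_k,\qquad R_m=\{b\}\cup\bigcup_{k>m}I_k\qquad(m\in\w).$$
Note that $I_k\cap I_l=\emptyset$ if $|k-l|>1$, and hence $L_0\cap R_0=\emptyset$. A set is {\em bounded} if it is covered by finitely many sets $I_k$. The {\em basic sets} at points of $I$ are the following:
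\begin{itemize}
\item $L_m$ at $a$, and $R_m$ at $b$;
\item $U[m]=U\cup(s^{-1}(U)\cdot L_m)\cup(t^{-1}(U)\cdot R_m)$ at $x\in J^\circ$, where $U\ni x$ is open in $J^\circ$;
\item $W_1\cdots W_n\cdot N$ at $g_1\dots g_nx$, where $W_i\ni g_i$ is open in $\Gamma$ and $N$ is basic at $x$;
\item $W_1\cdots W_n\cdot I^\circ$ at $g_1g_2\dots$, where $n\geq0$ and $W_i\ni g_i$ is open in $\Gamma$.
\end{itemize}
The basic sets at a point form a filter base whose intersection consists of this point. Basic sets at points of $I^\circ$ lie in $I^\circ$, and each such point has a basic set included in some $I_k\cup I_{k+1}$. We call a set $O\subset I$ open if each of its points has a basic set included in $O$.

\begin{lemma}\label{reg}
The basic sets at any point form a neighborhood base at it, and the space $I$ is regular.
\end{lemma}

\begin{proof}
Write $N'\prec N$ if every point of $I$ has a basic set which is either included in $N$ or disjoint from $N'$. Note that $a$ and $b$ have basic sets disjoint from any given bounded set. We check four facts.

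1. {\em $L_{m+2}\prec L_m$ and $R_{m+2}\prec R_m$, and $\Gamma_k\cdot I^\circ\prec I^\circ$.} The first relation holds because each set $I_k\cup I_{k+1}$ is included in $L_m$ or disjoint from $L_{m+2}$. The second is symmetric, and the third is clear.

2. {\em If $U',U$ are open in $J^\circ$, $U'$ is bounded and $\overline{U'}\subset U$, then $U'[m+2]\prec U[m]$.} The set $U'[m+2]$ is bounded, which takes care of $a$ and $b$. For a point of $J^\circ$ use $U[m]$ or $(J^\circ\setminus\overline{U'})[m]$. The latter set misses $U'[m+2]$ because $L_m\cap R_m=\emptyset$.

For a point $g\cdot u$ with $u\in I^\circ$, take an open $W\ni g$ such that each of the sets $s[W]$, $t[W]$ is included in $U$ or disjoint from $U'$. By Fact 1 there is a basic set $N$ at $u$ which is included in $L_m$ or disjoint from $L_{m+2}$, and which is included in $R_m$ or disjoint from $R_{m+2}$. If $W\cdot N$ meets $U'[m+2]$, then it is included in $s^{-1}(U)\cdot L_m$ or in $t^{-1}(U)\cdot R_m$.

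3. {\em Let $N'\prec N$ be subsets of $I^\circ$ with $N'$ bounded, and let $W'\subset\Gamma_k$ and $W\supset\overline{W'}$ be open in $\Gamma$. Then $W'\cdot N'$ is bounded and $W'\cdot N'\prec W\cdot N$.} For a point of $J^\circ$ use $J^\circ[m]$, where $m$ is so large that $L_m\cup R_m$ misses $N'$. For $g\cdot u$ with $u\in I^\circ$, take a basic set $N''$ at $u$ which is included in $N$ or disjoint from $N'$. Use $W\cdot N''$ if $g\in W$, and $(\Gamma\setminus\overline{W'})\cdot N''$ otherwise.

4. {\em For every basic set $N$ at a point $z$ there is a basic set $N'$ at $z$ with $N'\prec N$.} This follows from Facts 1--3 by induction on the number $n$ in the definition of basic sets.

If $N'\prec N$, then each point of $N'$ has a basic set included in $N$. So by Fact 4, for any $A\subset I$ the set of points having a basic set included in $A$ is open. Thus basic sets are neighborhoods of their points. Now $N'\prec N$ implies $\overline{N'}\subset N$, and hence $I$ is regular.
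\end{proof}

\begin{theorem}\label{rigid}
Every regular non-normal sequentially compact space $X$ embeds into a regular sequentially compact $\R$-rigid space $I$. If $X$ is separable (first countable), then so is $I$.
\end{theorem}

\begin{proof}
Let $I$ be the regular space defined above. The form of the basic sets shows that $J$ is a subspace of $I$ and that the multiplication $\Gamma\times I\to I$ is continuous. It also shows that $I$ is first countable if $X$ is. The finite strings with entries in given dense subsets of $\Gamma$ and $J^\circ$ are dense in $I$, so $I$ is separable if $X$ is.

Consider a sequence $\langle u_j:j\in\w\rangle$ in $I$. If no $I_k$ contains infinitely many terms, then a subsequence converges to $a$ or to $b$. Otherwise, passing to a subsequence, we can write $u_j=g_{1,j}\cdot u^1_j$, where the $g_{1,j}$ lie in a single $\Gamma_k$ and converge to a point $g_1$. Repeat this procedure with $\langle u^1_j\rangle$, and so on.

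If the process stops after $n$ steps, then by the continuity of the multiplication a subsequence of $\langle u_j\rangle$ converges to $g_1\cdots g_n\cdot a$ or to $g_1\cdots g_n\cdot b$. If it never stops, then a diagonal subsequence converges to the infinite string $g_1g_2\dots$, because $\Gamma\cdot I\subset I^\circ$. Hence $I$ is sequentially compact.

Finally, let $h:I\to\R$ be continuous. For every finite, possibly empty, string $w$ of elements of $\Gamma$ the function $x\mapsto h(w\cdot x)$ is continuous on $J$, so $h(w\cdot a)=h(w\cdot b)$. Applying this to $wg$, we get $h(w\cdot s(g))=h(w\cdot t(g))$ for all $g\in\Gamma$. Thus $h$ is constant on each set $w\cdot J_k$. Consecutive sets $J_k$ intersect and $J^\circ$ is dense in $J$, so $h$ is constant on $w\cdot J$. The sets $wg\cdot J$ and $w\cdot J$ share the point $w\cdot s(g)$. By induction on the length of $w$, the function $h$ is constant on the dense set of finite strings, and hence on $I$.
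\end{proof}

\begin{corollary}\label{crigid}
There exist in ZFC a regular separable sequentially compact $\R$-rigid space and a regular first countable countably compact $\R$-rigid space. If $\mathfrak t=\w_1$, in particular under CH, then there is a regular $\R$-rigid space which is separable, first countable and countably compact.
\end{corollary}

\begin{proof}
First countable countably compact Hausdorff spaces are regular and sequentially compact. Apply Theorem~\ref{rigid} to the following three spaces, respectively:
\begin{itemize}
\item the regular separable sequentially compact non-Tychonoff space of \cite[Theorem 5.1]{BZ};
\item the first countable countably compact non-normal Hausdorff space constructed by Vaughan \cite{Va79};
\item the separable first countable countably compact non-normal Hausdorff space constructed under $\mathfrak t=\w_1$ by Nyikos and Vaughan \cite{NV83}.\qedhere
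\end{itemize}
\end{proof}

\end{document}
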